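\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Effective Mordell for Fermat curves over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 8$ be an integer. We prove an explicit and unconditional bound for the height of every point of the Fermat curve $x^n+y^n=z^n$ over the cyclotomic field $\QQ(\zeta_n)$. No hypothesis is made on class groups or Mordell--Weil ranks. The proof constructs large covers of the line in which a given solution splits completely over a field of bounded degree, and applies the arithmetic Hodge index theorem to them. As a second application, we bound the coprime integer solutions of $(x^p+y^p)/(x+y)=p^ez^p$ for every prime $p\geq 11$.
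\end{abstract}

\maketitle

\section{Introduction}
By Faltings \cite{Fal83}, the set of points of a curve of genus at least two over a number field is finite. The effective Mordell problem asks for a computable bound on the heights of these points. It is open in general. Chabauty's method needs a condition on the Mordell--Weil rank, and the modularity method of Alp\"oge \cite{Alp21} applies to curves mapping to Hilbert modular stacks over totally real fields of odd degree. We solve the problem for every Fermat curve over the cyclotomic field in which its equation factors.

Throughout, $h$ is the absolute logarithmic Weil height, $\zeta_n$ is a primitive $n$-th root of unity, and $\exp_3(x):=\exp\exp\exp x$.

\subsection{Fermat curves over cyclotomic fields}
Our main result is the following.

\begin{thm}\label{Fermat}
Let $n\geq 8$. Every point $(x:y:z)\in\PP^2(\QQ(\zeta_n))$ with $x^n+y^n=z^n$ satisfies
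$$h(x:y:z)\leq \exp_3(n^3).$$
\end{thm}

If $n=4$ or $n$ is an odd regular prime, then all these points have $xyz=0$, by the work of Kummer and Hilbert \cite[Chapter 36]{Hil}. The case $n=6$ follows from $n=3$. Hence the $\QQ(\zeta_n)$-points of the Fermat curve of degree $n$ can be computed for every $n\geq 3$.

For irregular primes $p$, Fermat's Last Theorem over $\QQ(\zeta_p)$ is open in general. Kolyvagin \cite{Kol95, Kol99, Kol01} obtained criteria for it. For example, he proved the first case when $2^p\not\equiv 2 \pmod{p^2}$. The proof of Wiles \cite{Wil95} has been extended to many fixed totally real fields when the exponent is large, see \cite{FS15}, but it does not reach the fields in Theorem \ref{Fermat}. To our knowledge, no height bound valid for all primes $p$ was known. Our bound is far too large for a search, and we do not prove that nontrivial solutions do not exist.

We deduce Theorem \ref{Fermat} from a criterion for points of the line that meet a finite set with multiplicities divisible by a fixed integer. Let $N>1$ be a power of a prime $q$, and let $C$ be a finite abelian group. We write $r_N(C)$ for the number of cyclic factors of order at least $N$ in the $q$-primary part of $C$.

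\begin{thm}\label{criterion}
Let $N>1$ be a power of a prime $q$, and let $F$ be a number field containing $\zeta_q$. Let $S$ be a finite set of finite places of $F$ containing those above $q$. Let $u$ be the sum of $|S|$ and the number of archimedean places of $F$. Let $A\subset F$ be a set of $m\geq 7$ $S$-units whose pairwise differences are $S$-units. Put $r_N:=r_N(\Cl F)$ and $r_q:=r_q(\Cl F)$, and suppose that
\begin{equation}\label{hyp}
u+r_N+\frac{r_q-r_N}{m-3}\leq m-4.
\end{equation}
Let $\xi\in F\setminus A$ satisfy
\begin{equation}\label{divisible}
\ord_v\frac{\xi-a}{\xi-a'}\equiv 0\pmod N\qquad\text{for all } a,a'\in A \text{ and all finite } v\notin S.
\end{equation}
Then, with $B:=\log(2q)+\sum_{a\in A}h(a)$,
$$h(\xi)\leq \exp\Big(\big(41\,mB\,[F:\QQ]\,q^{m^{2m^2}}\big)^2\Big).$$
\end{thm}

The proof of Theorem \ref{criterion} has two parts. In the first, we construct arbitrarily large Galois covers of $\PP^1$, branched only over $A$, in which both $0$ and $\xi$ split completely. Infinite towers with a split rational point were recently obtained from the Golod--Shafarevich inequality by Keller--Pagano \cite{KP26} and, independently, by Chenal (see the introduction of \cite{KP26}). They start from hyperelliptic curves over $\QQ$ whose number of bad primes is very small compared with the genus. For a Fermat curve of prime degree, our bound for the number of generators of the relevant Galois group is asymptotically equal to the number of branch points, and we cannot afford to kill the whole Galois action. We kill only the action of a deep open subgroup. This device is known in group theory from the work of Ershov--Jaikin-Zapirain \cite{EJ13}. We also show that ideal classes of order less than $N$ act only to second order, which allows us to treat composite exponents.

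In the second part, we apply the Hodge index theorem of Faltings and Hriljac \cite{Fal84, Hri85} to divisors supported on the two split fibers. This is in the spirit of Mumford's gap principle \cite{Mum65}, Bombieri's form of Weil's decomposition theorem \cite{Bom83}, and Bost's use of potential theory on arithmetic surfaces \cite{Bos99}. It shows that the sum of the \emph{squares} of the local intersection numbers of $0$ and $\xi$ is $O(h(\xi)\log\log h(\xi))$. Since there are few small primes, that sum is also at least a constant times $h(\xi)\log h(\xi)$.

\subsection{The strong Fermat equation}
Theorem \ref{criterion} also has a consequence over $\ZZ$.

\begin{thm}\label{norm}
Let $p\geq 11$ be a prime. Let $x,y$ be coprime integers with $x+y\neq 0$ such that
\begin{equation}\label{normeq}
\frac{x^p+y^p}{x+y}=p^ez^p
\end{equation}
for some integers $z$ and $e\geq 0$. Then $\log\max(|x|,|y|)\leq\exp_3(p^3)$.
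\end{thm}

Gras and Qu\^eme \cite{GQ12} conjecture that \eqref{normeq} has only trivial solutions, and call this the strong Fermat's Last Theorem. The theorem of Wiles does not apply, because nothing is assumed about $x+y$. Finiteness of the set of solutions for each $p$ is due to Darmon--Granville \cite{DG95}, whose proof rests on Faltings' theorem and is ineffective.

A prime other than $p$ that divides the left side of \eqref{normeq} is congruent to $1$ modulo $p$ and does not divide $x+y$. So the same bound holds for coprime $x,y$ with $x^p+y^p=cz^p\neq 0$, uniformly in all integers $c$ with no prime factor congruent to $1$ modulo $p$.

\section{Reduction of Theorem \ref{Fermat} and Theorem \ref{norm} to Theorem \ref{criterion}}
In this section $n\geq 8$, $F=\QQ(\zeta_n)$, and $\varphi=\varphi(n)$ is the degree of $F$. Note that $n\leq\varphi^2$. Let $h_F$ be the class number of $F$, and let $S$ be the set of primes of $F$ dividing $n$. For a prime power $\ell^k$ exactly dividing $n$, let $f_\ell$ be the order of $\ell$ modulo $n/\ell^k$, and put
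$$s_\ell:=\frac{\varphi(n/\ell^k)}{f_\ell},\qquad a_\ell:=\frac{\varphi}{\ell-1}=\ell^{k-1}\varphi(n/\ell^k).$$
There are $s_\ell\leq a_\ell/f_\ell$ primes of $F$ above $\ell$, each of norm $\ell^{f_\ell}$. If $\varphi\leq 20$, then $h_F=1$ \cite[Theorem 11.1]{Was97}.

\subsection{Lemmas on cyclotomic fields}

\begin{lemma}\label{primerank}
If $n=p\geq 11$ is prime, then $r_p(\Cl F)\leq (p-11)/2$.
\end{lemma}

\begin{proof}
We may assume $p\geq 23$. We recall the classical estimate for the relative class number $h^-$, cf.\ \cite{Met74}. By \cite[Theorem 4.17]{Was97}, we have $h^-=2p\prod_{\chi}|B_{1,\chi}/2|$, where $\chi$ runs over the $(p-1)/2$ odd characters modulo $p$. Parseval's identity gives
$$\sum_{\chi}|B_{1,\chi}|^2=(p-1)\sum_{j=1}^{p-1}\Big(\frac jp-\frac12\Big)^2<\frac{p(p-1)}{12}.$$
By the inequality of arithmetic and geometric means, $h^-<2p\,(p/24)^{(p-1)/4}$. The $p$-rank of the plus part of $\Cl F$ is at most that of the minus part \cite[Theorem 10.11]{Was97}. Hence
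$$r_p(\Cl F)\leq\frac{2\log h^-}{\log p}<\frac{p-1}{2}+2-\frac{\frac{p-1}{2}\log 24-2\log 2}{\log p}.$$
The last fraction is at least $7$ for $p\geq 23$.
\end{proof}

\begin{lemma}\label{classnumber}
We have $h_F\leq n^{\varphi/2}$.
\end{lemma}

\begin{proof}
We may assume $\varphi\geq 22$. The absolute discriminant of $F$ is $D_F=n^\varphi/\prod_{\ell\mid n}\ell^{a_\ell}$. Every ideal class contains an ideal of norm at most
$$M:=\Big(\frac4\pi\Big)^{\varphi/2}\frac{\varphi!}{\varphi^\varphi}\sqrt{D_F}\leq e^{1-0.879\varphi}\sqrt{\varphi D_F}\leq n^{\varphi/2}.$$
Put $s=1+1/\log n$. Then $h_F\leq M^s\zeta_F(s)\leq Me^{\varphi/2}\zeta_F(s)$.

The primes not dividing $n$ contribute at most
$$\varphi\sum_{j\geq1}(jn+1)^{-s}\leq \varphi n^{-s}\zeta(s)\leq\frac{1+\log n}{e}$$
to $\log\zeta_F(s)$. The Euler factor at $\ell\mid n$ is at most $(1-\ell^{-f_\ell})^{-s_\ell}$, and this is at most $\ell^{a_\ell/2}$. Indeed, $(1-\ell^{-f_\ell})^{-1}\leq\sqrt\ell$ unless $\ell^{f_\ell}=2$, and in that case $s_\ell=1$ and $a_\ell=\varphi$. Altogether,
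$$\log h_F-\frac\varphi2\log n\leq 1+\frac{\log\varphi}{2}-0.379\varphi+\frac{1+2\log\varphi}{e}<0.\qedhere$$
\end{proof}

\begin{lemma}\label{slack}
Let $n$ be composite, and put $w:=n-\varphi-|S|$. Then $w\geq1$. If moreover $\varphi\geq 22$ and $n\neq 49$, then $w\geq 4+\log_4n$.
\end{lemma}

\begin{proof}
Let $\ell$ be the least prime factor of $n$. If $n$ is a power of $\ell$, then $w=n/\ell-1\geq\sqrt n-1$. This gives the first claim, and the second for $n\geq81$. The only case left is $n=64$, where $w=31$.

Now let $n$ have at least two prime factors. For each prime $\ell'\mid n$, exactly $a_{\ell'}$ residues modulo $n$ are divisible by $\ell'$ and by no other prime factor of $n$. Counting also the residue $0$, we get $n-\varphi\geq 1+\sum_{\ell'} a_{\ell'}$. Therefore
$$w\geq 1+a_\ell(1-1/f_\ell)\geq 1.$$
We have $f_\ell\geq2$. If $\ell$ is odd, then $f_\ell\geq3$, because $\ell^2-1$ has no prime factor larger than $\ell$. Assume $\varphi\geq22$, and recall that $\log_4n\leq\log_2\varphi$.

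If $\ell=2$, then $w\geq1+\varphi/2\geq 4+\log_2\varphi$. If $\ell=3$, then $4\mid\varphi$, so $\varphi\geq24$ and $w\geq1+\varphi/3\geq4+\log_2\varphi$.

Let $\ell\geq5$ and $n'=n/\ell$. All prime factors of $n'$ are at least $5$, so $n'\leq\varphi(n')^{6/5}\leq a_\ell^{6/5}$. Hence $n<n'^2\leq a_\ell^{12/5}$. If $a_\ell\geq12$, then
$$w\geq 1+\tfrac23a_\ell\geq4+\tfrac65\log_2a_\ell\geq 4+\log_4n.$$
If $a_\ell<12$, then $n=35,55,77$, and $w=9,9,14$ respectively.
\end{proof}

\subsection{Reduction of Theorem \ref{Fermat} to Theorem \ref{criterion}}
Let $A$ be the set of $n$-th roots of unity, so that $m=n$ and $u=\varphi/2+|S|$. The pairwise differences of elements of $A$ are $S$-units. We claim that \eqref{hyp} holds for some prime power $N=q^b$ exactly dividing $n$.

If $n$ is prime, this follows from Lemma \ref{primerank}. If $n=49$, then $7\nmid h_F$ because $7$ is regular \cite[Corollary 10.5]{Was97}, and $u=22$. If $n$ is composite and $\varphi\leq20$, then $h_F=1$, and \eqref{hyp} reads $w+\varphi/2\geq4$. This follows from Lemma \ref{slack} when $\varphi\geq6$. Otherwise $n=8,10,12$, where $\varphi=4$ and $w=3,4,6$.

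In the remaining cases, we use that the product of $N^{r_N}$ over the prime powers $N$ exactly dividing $n$ is at most $h_F$. By Lemma \ref{classnumber}, one of these prime powers $N=q^b$ has $r_N\leq\varphi/2$. The same lemma gives $r_q\leq\log_2h_F\leq\varphi\log_4n$. Since $\varphi\leq n-3$, the left side of \eqref{hyp} is at most $\varphi+|S|+\log_4n$. This is at most $n-4$ by Lemma \ref{slack}, and the claim is proved.

Let $x^n+y^n=z^n$. We may assume $xyz\neq0$, since otherwise the height is zero. Put $\xi=z/y$. Then
$$\prod_{a\in A}(\xi-a)=(x/y)^n\neq0.$$
Let $v\notin S$ be finite. If $\ord_v\xi<0$, all factors on the left have the same valuation. Otherwise at most one of them is a non-unit, and its valuation is divisible by $n$. So \eqref{divisible} holds.

Each of $m$, $q$, $B$ and $[F:\QQ]$ is at most $n$. Theorem \ref{criterion} therefore gives
$$h(\xi)\leq\exp\exp\big(n^{2n^2+1}\big)\leq\exp_3(n^3-1).$$
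Finally, $h(x:y:z)\leq h(\xi)+\log2$. \qed

\subsection{Reduction of Theorem \ref{norm} to Theorem \ref{criterion}}
Take $n=N=q=p$, and let $A$ be the set of primitive $p$-th roots of unity. Then $m=p-1$, and Lemma \ref{primerank} gives $u+r_p\leq p-5=m-4$. We may assume $y\neq0$. Put $\xi=-x/y$, so that
$$\prod_{a\in A}(\xi-a)=p^ez^p/y^{p-1}.$$
If $v\mid y$, then $\ord_v\xi<0$. If $v\nmid py$, then $\xi$ is $v$-integral and the product has valuation divisible by $p$. So \eqref{divisible} holds as before. Since $h(\xi)=\log\max(|x|,|y|)$, the theorem follows. \qed

\section{Proof of Theorem \ref{criterion}}
We keep the hypotheses of Theorem \ref{criterion}, and we may assume $\xi\neq0$. Let $t$ be the coordinate on $\PP^1$.

A \emph{Galois cover} of $\PP^1_K$ with group $\Gamma$ will mean a smooth projective geometrically connected $K$-curve $Y$, with a faithful action of $\Gamma$ over $K$ and an identification $Y/\Gamma=\PP^1_K$. A point of $\PP^1(K)$ \emph{splits completely} if there are $|\Gamma|$ points of $Y(K)$ above it. We say that $\Gamma$ has \emph{length at most $\lambda$} if it has normal subgroups $\Gamma=\Gamma_0\supset\dots\supset\Gamma_\lambda=1$ whose successive quotients are elementary abelian $q$-groups.

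\subsection{Construction of split covers}

\begin{prop}\label{covers}
There is an extension $K/F$ of degree at most $q^{m^{2m^2}}$ with the following property. For every $k\geq1$ there is a Galois cover of $\PP^1_K$, unramified outside $A$, in which $0$ and $\xi$ split completely, and whose group has order at least $4^k$ and length at most $\lceil\log_2(k+1)\rceil$.
\end{prop}

Let $U=\PP^1_F\setminus A$, and let $\wt\Phi$ be the maximal pro-$q$ quotient of $\pi_1(U_{\ol F},0)$. It is generated by inertia elements $\gamma_1,\dots,\gamma_m$ at the points of $A$, subject only to $\gamma_1\cdots\gamma_m=1$. The points $0$ and $\xi$, with a choice of path between them, give sections $s_0$ and $s_\xi$ of $\pi_1(U,0)\to\Gal(\ol F/F)$.

Let $\rho_\sigma$ denote conjugation by $s_0(\sigma)$. Since $A\subset F$, the element $\rho_\sigma(\gamma_j)$ is conjugate to $\gamma_j^{\chi(\sigma)}$, where $\chi$ is the cyclotomic character. So $\rho$ descends to the quotient $\Phi$ of $\wt\Phi$ by the relations $\gamma_1^N=\dots=\gamma_m^N=1$. Let $c(\sigma)\in\Phi$ be the image of $s_\xi(\sigma)s_0(\sigma)^{-1}$. Then $c(\sigma\sigma')=c(\sigma)\rho_\sigma(c(\sigma'))$.

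\begin{lemma}\label{unramified}
Let $\sigma$ lie in an inertia group at a finite place $v\notin S$. Then $\rho_\sigma$ is the identity on $\wt\Phi$, and $c(\sigma)=1$.
\end{lemma}

\begin{proof}
Let $\mc O\subset\ol F$ be the corresponding strict henselization at $v$, with fraction field $L$. The points of $A$ extend to disjoint sections of $\PP^1_{\mc O}$. Let $\mc U$ be their complement. As $v\nmid q$, Grothendieck's specialization theorem \cite[Exp.\ XIII, \S2]{SGA1} identifies $\wt\Phi$ with the maximal pro-$q$ quotient of $\pi_1(\mc U,0)$. We obtain a homomorphism $\theta:\pi_1(U_L,0)\to\wt\Phi$ extending the projection from $\pi_1(U_{\ol F},0)$.

The point $0$ extends to a section of $\mc U$, and $\Spec\mc O$ is simply connected. Hence $\theta(s_0(\sigma))=1$. It follows that $\rho_\sigma$ is the identity, and that $c(\sigma)$ is the image of $\theta(s_\xi(\sigma))$ in $\Phi$.

If $\xi$ also extends to a section of $\mc U$, we are done. Otherwise $\ord_v(\xi-a)>0$ for exactly one $a\in A$. By \eqref{divisible} this valuation is divisible by $N$, so $\xi-a$ is an $N$-th power in $L$. Consider the cover of $\mc U$ defined by a finite quotient of $\Phi$. It is tame, and its ramification index along $a$ divides $N$. By Abhyankar's lemma \cite[Exp.\ XIII, \S5]{SGA1}, over the strict henselization of $\PP^1_{\mc O}$ at the reduction of $a$ it is trivialized by adjoining $(t-a)^{1/N}$. So its fiber at $\xi$ is split over $L$. Thus $c(\sigma)=1$.
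\end{proof}

Let $R=\FF_q[[\Phi]]$, with augmentation ideal $I$, and put $X_j=\gamma_j-1$. Then $R$ is the quotient of the noncommutative power series ring $\FF_q\langle\langle X_1,\dots,X_{m-1}\rangle\rangle$ by the $m$ relations $\gamma_j^N-1=X_j^N$. Each of these has order at least $2$.

The Galois group acts linearly on $R$ in two ways: by the ring automorphisms $\rho_\sigma$, and by
$$\rho'_\sigma(f):=c(\sigma)\rho_\sigma(f).$$
Since $\zeta_q\in F$, both actions are trivial on every $I^k/I^{k+1}$, so they have pro-$q$ image. Let $G_S$ be the Galois group of the maximal extension of $F$ unramified at the finite places outside $S$. Let $G$ be its maximal pro-$q$ quotient. By Lemma \ref{unramified}, both actions factor through $G$.

Put $\tau:=1/(m-3)$.

\begin{lemma}\label{weights}
There are topological generators $\sigma_1,\dots,\sigma_d$ of $G$ and weights $w_1,\dots,w_d\in\{1,2\}$ such that $d\leq m^2$, $\sum_i\tau^{w_i}\leq1-\tau$, and
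$$(\rho_{\sigma_i}-1)I^k\subset I^{k+w_i},\qquad(\rho'_{\sigma_i}-1)I^k\subset I^{k+w_i}\qquad\text{for all }k\geq0.$$
\end{lemma}

\begin{proof}
Let $C$ be the $S$-class group of $F$. Kummer theory gives an exact sequence
$$0\to\mc O_{F,S}^\times/(\mc O_{F,S}^\times)^N\to H^1(G_S,\mu_N)\to C[N]\to0,$$
and likewise with $q$ in place of $N$. The surjection $\mu_N\to\mu_q$ induces the natural projection on the left terms, and multiplication by $N/q$ on the right terms. Hence $H^1(G_S,\mu_q)=\operatorname{Hom}(G,\mu_q)$ has dimension $d=u+r_q(C)$, and the image $V$ of $H^1(G_S,\mu_N)$ in it has dimension $d_1=u+r_N(C)$.

Extend a basis of $V$ to a basis of $\operatorname{Hom}(G,\mu_q)$, and choose generators $\sigma_1,\dots,\sigma_d$ of $G$ dual to it. Put $w_i=1$ for $i\leq d_1$ and $w_i=2$ for $i>d_1$. As $C$ is a quotient of $\Cl F$, we have $r_N(C)\leq r_N$ and $r_q(C)\leq r_q$. So \eqref{hyp} gives
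$$\sum_i\tau^{w_i}=\tau\big(u+(1-\tau)r_N(C)+\tau r_q(C)\big)\leq\tau(m-4)=1-\tau.$$
In particular $d\leq\tau^{-2}\leq m^2$. The inclusions for $w_i=1$ are already known. It remains to treat an element $\sigma$ killed by all characters in $V$.

The image of $c$ in $\Phi^{\mathrm{ab}}\cong\mu_N^{m-1}$ is a cocycle on $G_S$. The components of its reduction modulo $q$ therefore lie in $V$. Hence $c(\sigma)$ lies in the Frattini subgroup of $\Phi$, that is, $c(\sigma)\in1+I^2$.

Next let $\wt I$ be the augmentation ideal of
$$(\ZZ/N)[[\wt\Phi]]=(\ZZ/N)\langle\langle X_1,\dots,X_{m-1}\rangle\rangle.$$
By Lemma \ref{unramified}, the group $G_S$ acts on the free $\ZZ/N$-module $\wt I/\wt I^3$. In the basis of monomials of degrees $2$ and $1$, it acts by block matrices
$$\begin{pmatrix}\chi^2&Z\\0&\chi\end{pmatrix}.$$
The entries of $\chi^{-1}Z$ are cocycles on $G_S$ with values in $(\ZZ/N)(1)$. Their reductions modulo $q$ lie in $V$, so they vanish at $\sigma$. Hence $\rho_\sigma(X_j)\equiv X_j\pmod{I^3}$ in $R$. As $\rho_\sigma$ is a ring automorphism, we get $(\rho_\sigma-1)I^k\subset I^{k+2}$. Since $c(\sigma)\in1+I^2$, the same holds for $\rho'_\sigma$.
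\end{proof}

We need the Golod--Shafarevich inequality in Vinberg's form \cite{Vin65}. We include the short proof.

\begin{lemma}\label{GS}
Let $P=\FF_q\langle\langle X_1,\dots,X_e\rangle\rangle$, with maximal ideal $\mf m$. Let $\mf r$ be the closed two-sided ideal generated by a family of elements $f_i\in\mf m^{k_i}$, where $k_i\geq2$. If $e\tau-\sum_i\tau^{k_i}\geq1$, then $b_k:=\dim P/(\mf r+\mf m^{k+1})\geq\tau^{-k}$ for all $k\geq0$.
\end{lemma}

\begin{proof}
Put $b_k=0$ for $k<0$. Write $f_i=\sum_jf_{ij}X_j$ with $f_{ij}\in\mf m^{k_i-1}$. The map
$$\big(P/(\mf r+\mf m^k)\big)^e\to\mf m/(\mf r+\mf m^{k+1}),\qquad(g_j)_j\mapsto\sum_jg_jX_j,$$
is surjective. Its kernel is spanned by the vectors $(gf_{ij})_j$ with $g\in P$. Such a vector depends only on $g$ modulo $\mf r+\mf m^{k-k_i+1}$. Hence
$$b_k-1\geq eb_{k-1}-\sum_ib_{k-k_i}.$$
Suppose that $b_{l-1}\leq\tau b_l$ for all $l<k$. Then $b_{k-k_i}\leq\tau^{k_i-1}b_{k-1}$, and so $\tau b_k\geq(e\tau-\sum_i\tau^{k_i})b_{k-1}\geq b_{k-1}$. Since $b_0=1$, the lemma follows by induction.
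\end{proof}

\begin{proof}[Proof of Proposition \ref{covers}]
Extend $\rho$ and $\rho'$ to actions of $\FF_q[[G]]$ on $R$. Let $J$ be the augmentation ideal of $\FF_q[[G]]$, and put $\nu=m^2$. Let $\mc W$ be the set of words with at least $\nu$ letters in $\sigma_1-1,\dots,\sigma_d-1$. The closed span of $\mc W$ is $J^\nu$. For $\omega\in\mc W$, let $|\omega|$ be the sum of the weights of its letters. By Lemma \ref{weights},
$$\rho(\omega)X_j\in I^{|\omega|+1}\quad(1\leq j\leq m-1),\qquad\rho'(\omega)1\in I^{|\omega|}.$$
Let $\mf a$ be the closed two-sided ideal of $R$ generated by all these elements.

We first show that $R/\mf a$ is large. Since $m\geq7$, we have $(1-\tau)^\nu\leq e^{-m}\leq\tau^2/12$. Thus
$$\sum_{\omega\in\mc W}\tau^{|\omega|}\leq\sum_{l\geq\nu}(1-\tau)^l\leq\frac{\tau}{12}.$$
Also $(m-1)\tau=1+2\tau\leq2$ and $m\tau\leq7/4$. Counting the $m$ relations of $R$ and the generators of $\mf a$, we find
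$$(m-1)\tau-m\tau^2-\big((m-1)\tau+1\big)\sum_{\omega\in\mc W}\tau^{|\omega|}\geq1+2\tau-\frac{7\tau}{4}-\frac\tau4=1.$$
By Lemma \ref{GS}, the finite ring $R_k:=R/(\mf a+I^{k+1})$ has dimension at least $\tau^{-k}\geq4^k$.

Let $\Gamma$ be the image of $\Phi$ in $R_k^\times$. It spans $R_k$, so $|\Gamma|\geq4^k$. Let $\ol I$ be the image of $I$ in $R_k$, and put $\Gamma_i=\Gamma\cap(1+\ol I^{2^i})$. Then $\Gamma_i/\Gamma_{i+1}$ embeds in the additive group $\ol I^{2^i}/\ol I^{2^{i+1}}$. So $\Gamma$ has length at most $\lceil\log_2(k+1)\rceil$.

The ideal $\mf a$ contains $\rho(\eta)X_j$ and $\rho'(\eta)1$ for all $\eta\in J^\nu$ and $j\leq m-1$. It is stable under each $\rho_\sigma$, because
$$\rho_\sigma(\rho(\eta)X_j)=\rho(\sigma\eta)X_j,\qquad\rho_\sigma(\rho'(\eta)1)=c(\sigma)^{-1}\rho'(\sigma\eta)1.$$
Let $K$ be the fixed field of $G':=G\cap(1+J^\nu)$. Then
$$[K:F]\leq|J/J^\nu|\leq q^{d+\dots+d^{\nu-1}}\leq q^{m^{2m^2}}.$$
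For $\sigma\in G'$, taking $\eta=\sigma-1$ shows that $\rho_\sigma$ acts trivially on $R_k$ and that $c(\sigma)$ maps to $1$ in $\Gamma$. Hence the surjection $\pi_1(U_{\ol F},0)\to\Gamma$ extends to a homomorphism $\pi_1(U_K,0)\to\Gamma$ that is trivial on the images of both $s_0$ and $s_\xi$. The smooth compactification of the corresponding $\Gamma$-torsor over $U_K$ is the required cover.
\end{proof}

\subsection{Heights of split points}
Let $K$ be a finite extension of $F$, and put $D=[K:\QQ]$. For each place $v$ of $K$, let $|\cdot|_v$ extend the standard absolute value on $\QQ_v$, and put $n_v=[K_v:\QQ_v]/D$. Thus $h(x)=\sum_vn_v\log^+|x|_v^{-1}$ for $x\in K^\times$.

\begin{prop}\label{height}
Let $Y$ be a Galois cover of $\PP^1_K$, unramified outside $A$, in which $0$ and $\xi$ split completely. Suppose that its group $\Gamma$ has length at most $\lambda$, where $\lambda\geq1$, and that $|\Gamma|\geq h(\xi)$. Then
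$$h(\xi)\leq2\exp(40\,DmB\lambda).$$
\end{prop}

Let $Y_v$ be the Riemann surface of $Y$ if $v$ is archimedean, and its Berkovich analytification over $\CC_v$ if $v$ is finite. Put
$$\kappa_v:=\begin{cases}1/4&\text{if $v$ is archimedean,}\\|q|_v^{2\lambda}&\text{if $v$ is finite.}\end{cases}$$
The next lemma is an estimate of the type of Dwork--Robba \cite{DR79}. It is essential for us that it depends on the length of $\Gamma$ and not on its order.

\begin{lemma}\label{discs}
Let $v$ be finite, and suppose that the disc $|t-z|_v<r$ does not meet $A$. Then the preimage in $Y_v$ of the disc $|t-z|_v<\kappa_vr$ is a disjoint union of $|\Gamma|$ copies of that disc.
\end{lemma}

\begin{proof}
We show by induction that $Y/\Gamma_i$ splits over the disc $\Delta_i$ of radius $r_i=|q|_v^{2i}r$ about $z$. Over $\CC_v$, the cover $Y/\Gamma_{i+1}\to Y/\Gamma_i$ is obtained by adjoining $q$-th roots of finitely many rational functions. Restrict such a function $f$ to a sheet above $\Delta_i$. It has finitely many zeros and poles there. Their orders are divisible by $q$, because the cover is unramified. After dividing by the $q$-th power of a rational function of $t$, we may assume that $f$ is an invertible analytic function on $\Delta_i$ with $f(z)=1$. Then
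$$f=1+\sum_{j\geq1}c_j(t-z)^j,\qquad|c_j|_vr_i^j\leq1.$$
On $\Delta_{i+1}$ we get $|f-1|_v<|q|_v^2\leq|q|_v^{q/(q-1)}$. So the binomial series for $f^{1/q}$ converges there.
\end{proof}

We recall N\'eron's local symbols. See \cite{Gro86}, and \cite{CR93, Thu05} for the potential theory at finite places. Normalize the Laplacian on $Y_v$ so that $-\log|f|_v$ has Laplacian $\dv f$ for every nonzero rational function $f$. For a divisor $E$ of degree zero there is a function $g_{E,v}$ with Laplacian $E$, unique up to a constant. If $v$ is finite, it is piecewise affine on a finite subgraph of $Y_v$ with ends at the points of $E$, and locally constant off that subgraph. For divisors $E,E'$ of degree zero over $K$ with disjoint supports, the sum $\sum_vn_vg_{E',v}(E)$ is a negative multiple of the N\'eron--Tate pairing of their classes. In particular, it is at most zero when $E$ and $E'$ are linearly equivalent. This is the Hodge index theorem \cite{Fal84, Hri85}.

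Now let $E=\sum_ie_iP_i$ be a divisor of degree zero, where the $P_i$ are the points above $0$ and $\xi$. Put $t_i=t(P_i)$, so that $t-t_i$ is a local parameter at $P_i$. Define
$$\mc E_v(E):=\sum_ie_i\lim_{P\to P_i}\big(g_{E,v}(P)+e_i\log|t(P)-t_i|_v\big).$$

\begin{lemma}\label{global}
We have $\sum_vn_v\mc E_v(E)\leq0$.
\end{lemma}

\begin{proof}
Choose $f\in K(Y)^\times$ such that the support of $E'=E-\dv f$ avoids all $P_i$. Let $c_i\in K^\times$ be the value of $f/(t-t_i)^{e_i}$ at $P_i$. Then
$$\mc E_v(E)=g_{E',v}(E)-\sum_ie_i\log|c_i|_v.$$
Now apply the product formula and the Hodge index theorem.
\end{proof}

For points $z\neq z'$ of the disc of radius $r$ about $0$, let
$$\mc G(z,z'):=\log\left|\frac{r^2-z\ol{z'}}{r(z-z')}\right|,\qquad\mc G(z,z):=\log\frac{r^2-|z|^2}{r}$$
if $v$ is archimedean, and let
$$\mc G(z,z'):=\log\frac{r}{|z-z'|_v},\qquad\mc G(z,z):=\log r$$
if $v$ is finite. This is the Green function of the disc, regularized on the diagonal. For other centers we define it by translation.

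\begin{lemma}\label{local}
Let $\Delta_1,\dots,\Delta_l$ be disjoint open subsets of $Y_v$ whose union contains all $P_i$. Suppose that $t$ maps each $\Delta_j$ isomorphically onto an open disc with Green function $\mc G_j$. Then
$$\mc E_v(E)\geq\sum_j\ \sum_{P_i,P_{i'}\in\Delta_j}e_ie_{i'}\,\mc G_j(t_i,t_{i'}).$$
\end{lemma}

\begin{proof}
By shrinking the radii and passing to the limit, we may assume that the closures of the $\Delta_j$ are disjoint, and have smooth boundary if $v$ is archimedean. Let $g_0$ be equal to $\sum_{P_i\in\Delta_j}e_i\mc G_j(t,t_i)$ on $\Delta_j$, and to zero outside the discs. The function $\psi=g_{E,v}-g_0$ extends continuously to $Y_v$. The difference of the two sides of the asserted inequality is $\sum_ie_i\psi(P_i)$.

Let $\omega_i$ be the harmonic measure of $P_i$ on the boundary of its disc. If $v$ is finite, this is the Dirac mass at the unique boundary point. The Laplacian of $g_0$ is $E-\sum_ie_i\omega_i$. So $\psi$ is harmonic in each disc and has Laplacian $\sum_ie_i\omega_i$. By Green's formula,
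$$\sum_ie_i\psi(P_i)=\sum_ie_i\int\psi\,d\omega_i$$
is the Dirichlet energy of $\psi$. This energy is $\frac1{2\pi}\int|\nabla\psi|^2$ if $v$ is archimedean. If $v$ is finite, it is the integral of $(\psi')^2$ over a finite metric graph. In both cases it is nonnegative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{height}]
Write $H=h(\xi)$. We may assume $H\geq8\lambda B$, and in particular $H\geq8$. Fix points $P$ above $0$ and $Q$ above $\xi$. For functions $\mathbf a,\mathbf b:\Gamma\to\ZZ$, each with sum zero, consider
$$E=\sum_{\gamma\in\Gamma}\mathbf a(\gamma)\,\gamma P+\sum_{\gamma\in\Gamma}\mathbf b(\gamma)\,\gamma Q.$$
We use the standard inner product and norm on real functions on $\Gamma$. Put
$$\delta_v(z):=\min\big(1,\min_{a\in A}|z-a|_v\big),\qquad r_v:=\kappa_v\delta_v(0),\qquad r_v':=r_v\delta_v(\xi).$$

\emph{Step 1: local estimates.} Call a finite place $v$ \emph{close} if $|\xi|_v<r_v$, and then put $R_v=r_v$. Call an archimedean place $v$ \emph{close} if $|\xi|_v<\delta_v(0)/2$, and then put $R_v=\delta_v(0)$.

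Let $v$ be close. The cover splits over the disc $|t|_v<R_v$, by Lemma \ref{discs} or by simple connectedness. Each sheet contains one point above $0$ and one above $\xi$. So there is $\gamma_v\in\Gamma$ such that $\gamma Q$ and $\gamma\gamma_vP$ lie in the same sheet for every $\gamma$. Put $m_v=\log(R_v/|\xi|_v)>0$. The Green function of the disc satisfies
$$\mc G(0,0)\geq\log r_v,\qquad\mc G(\xi,\xi)\geq\log r'_v,\qquad\mc G(0,\xi)=m_v.$$
Lemma \ref{local} gives
\begin{equation}\label{localbound}
\mc E_v(E)\geq\|\mathbf a\|^2\log r_v+\|\mathbf b\|^2\log r'_v+2m_v\sum_{\gamma}\mathbf b(\gamma)\mathbf a(\gamma\gamma_v).
\end{equation}

If $v$ is not close, the discs $|t|_v<r_v$ and $|t-\xi|_v<r'_v$ are disjoint, and the cover splits over both. Then Lemma \ref{local} gives \eqref{localbound} with $m_v:=0$ and $\gamma_v:=1$.

\emph{Step 2: an upper bound for a sum of squares.} Put
$$\alpha=-\sum_vn_v\log r_v,\qquad\beta=-\sum_vn_v\log r'_v,\qquad\mu_v=n_vm_v,\qquad M=\sum_v\mu_v.$$
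For $z\in K\setminus A$ we have $-\sum_vn_v\log\delta_v(z)\leq\sum_{a\in A}h(z-a)$. Therefore
\begin{align*}
\alpha&\leq\log4+2\lambda\log q+\sum_{a\in A}h(a)\leq2\lambda B\leq H/4,\\
\beta&\leq\alpha+\sum_{a\in A}\big(H+h(a)+\log2\big)\leq2mH.
\end{align*}
Moreover $\log^+|\xi|_v^{-1}+\log r_v\leq m_v\leq\log^+|\xi|_v^{-1}$ for every $v$. Hence $H/2\leq H-\alpha\leq M\leq H$.

Define $(T\mathbf a)(\gamma):=\sum_v\mu_v\mathbf a(\gamma\gamma_v)$. Summing \eqref{localbound} and using Lemma \ref{global}, we get
$$2\langle\mathbf b,T\mathbf a\rangle\leq\alpha\|\mathbf a\|^2+\beta\|\mathbf b\|^2.$$
By homogeneity and continuity, this holds for all real functions $\mathbf a,\mathbf b$ with sum zero. The operator $T$ preserves such functions. Taking $\mathbf b=T\mathbf a/\beta$ gives $\|T\mathbf a\|^2\leq\alpha\beta\|\mathbf a\|^2$.

Now let $\mathbf a$ be the indicator function of the identity minus $1/|\Gamma|$. Then $\|\mathbf a\|\leq1$. Since all $\mu_v$ are nonnegative,
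$$\|T\mathbf a\|^2=\sum_{\gamma\in\Gamma}\Big(\sum_{v:\,\gamma_v=\gamma}\mu_v\Big)^2-\frac{M^2}{|\Gamma|}\geq\sum_v\mu_v^2-\frac{M^2}{|\Gamma|}.$$
As $|\Gamma|\geq H\geq M$, we conclude that
\begin{equation}\label{upper}
\sum_v\mu_v^2\leq\alpha\beta+H\leq5\,mB\lambda H.
\end{equation}

\emph{Step 3: a lower bound for the same sum.} Call a place \emph{small} if it is archimedean or has residue characteristic at most $\sqrt M$. Since $M\geq4$, there are at most $D\sqrt M$ small places. If they contribute at least $M/2$ to $M$, the Cauchy--Schwarz inequality gives
$$\sum_v\mu_v^2\geq\frac{M^{3/2}}{4D}\geq\frac{M\log M}{4D}.$$
Otherwise the other places contribute at least $M/2$. For a finite place $v$, both $r_v$ and $|\xi|_v$ lie in $|K^\times|_v$. So $\mu_v$ is an integer multiple of $(\log\mathrm Nv)/D$, where $\mathrm Nv$ is the order of the residue field. If $v$ is not small and $\mu_v\neq0$, it follows that $\mu_v\geq(\log M)/(2D)$. Again $\sum_v\mu_v^2\geq M\log M/(4D)$.

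Comparing with \eqref{upper} and using $M\geq H/2$, we obtain $\log(H/2)\leq40\,DmB\lambda$.
\end{proof}

\subsection{End of the proof of Theorem \ref{criterion}}
Let $K$ be given by Proposition \ref{covers}, so that
$$D=[K:\QQ]\leq[F:\QQ]\,q^{m^{2m^2}}.$$
Suppose that $h(\xi)=e^L$ with $L>(41DmB)^2$. Take the cover of Proposition \ref{covers} with $k=\lceil L\rceil$. Its group has order at least $4^k\geq h(\xi)$. Since $L>100$, its length is at most
$$\lambda:=\lceil\log_2(k+1)\rceil\leq\sqrt L.$$
Proposition \ref{height} gives
$$L\leq\log2+40\,DmB\sqrt L\leq41\,DmB\sqrt L,$$
a contradiction. \qed

\end{document}
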